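\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{define}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{col}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newcommand{\nd}{\overline{d}}
\newcommand{\ex}{\mathrm{ex}}

\begin{document}

\title{A deficiency theorem for clique tilings of every size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freschi, Hyde and Treglown determined how many edges an $n$-vertex graph $G$ can have if the join $G*K_t$ has no $K_r$-factor. We determine exactly, for all $n,t,s$ and all $r\geq 3$, how many edges $G$ can have if $G*K_t$ does not contain $s$ vertex-disjoint copies of $K_r$. Their theorem is the case $rs=n+t$. The case $t=0$ gives the Tur\'an number $\ex(n,sK_r)$ for all values of the parameters. This solves the problem, posed by Allen, B\"ottcher, Hladk\'y and Piguet, of finding a density version of the Hajnal--Szemer\'edi theorem.
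\end{abstract}
\maketitle

\section{Introduction}

One way to measure how far a graph $G$ is from containing a spanning structure is to count the dominating vertices that must be added before the structure appears. This number was named the \emph{deficiency} of $G$ by Nenadov, Sudakov and Wagner~\cite{nsw}. Write $G*K_t$ for the \emph{join} of $G$ and $K_t$, in which $t$ new vertices are made adjacent to each other and to all of $V(G)$. The associated extremal problem is to maximise $e(G)$ given that $G*K_t$ lacks the structure.

This paper concerns \emph{$K_r$-tilings}, that is, collections of vertex-disjoint copies of $K_r$. We write $sK_r$ for a tiling with $s$ members, and call a spanning tiling a \emph{$K_r$-factor}. The basic result on such tilings is the Hajnal--Szemer\'edi theorem, which we use in the following form.

\begin{thm}[Hajnal and Szemer\'edi~\cite{hs}]\label{hs}
If every vertex of a graph $H$ is non-adjacent to fewer than $p$ other vertices, then $V(H)$ can be partitioned into $p$ cliques whose sizes differ by at most one.
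\end{thm}

The deficiency problem for $K_3$-factors was solved in~\cite{nsw} for large $n$ and $t\leq n/1000$. Freschi, Hyde and Treglown then settled it for $K_r$-factors in general. The case $t=0$ of their result is due to Akiyama and Frankl~\cite{af}.

\begin{thm}[Freschi, Hyde and Treglown~\cite{fht}]\label{fht}
Let $n\geq2$, $t\geq 0$ and $r\geq3$ satisfy $t<(r-1)n$ and $r|(n+t)$. Put $k:=\lceil\frac{t+1}{r-1}\rceil$, and let $q$ be the remainder of $t$ modulo $r-1$. If $G$ has $n$ vertices and $G*K_t$ has no $K_r$-factor, then
\[
e(G)\leq\binom n2-\min\left\{\binom{\frac{n+t}{r}+1}{2},\ \binom k2+k(n-k-(r-2-q))\right\}.
\]
\end{thm}

\subsection{A deficiency result for $K_r$-tilings}
We extend Theorem~\ref{fht} from factors to tilings of every size. Let $x^+:=\max\{x,0\}$. For integers $j\geq1$ and $x\geq0$, let
\[
\tau_j(x):=\sum_{i\geq1}(x-ij)^+,
\]
which is the number of non-edges of the $j$-partite Tur\'an graph $T_j(x)$ on $x$ vertices.

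\begin{thm}\label{main}
Let $r\geq3$, $s\geq1$ and $t,u\geq0$ be integers with $t<(r-1)s$, and let $n:=rs+u-t$. Call an integer $j\geq1$ \emph{admissible} if $t<(r-j)s$, and in this case put $k_j:=\lceil\frac{t+1}{r-j}\rceil$. Let $f(u,s,t)$ be the smallest of the numbers
\[
a_j(u,s):=\tau_j(u+js+1)\quad\text{and}\quad
b_j(u,s,t):=\sum_{i=1}^{u+k_j}\big(rs+u+1-(r-j)k_j-ij\big)^+
\]
for admissible $j$, together with, if $\sigma:=s-t$ is positive, the number
\[
c(n,\sigma):=\min_{2\sigma-1\leq z\leq n}\left\{\binom z2-\binom{2\sigma-1}{2}+\tau_{r-2}(n-z)\right\}.
\]
If $G$ is an $n$-vertex graph such that $G*K_t$ does not contain $sK_r$, then
\[
e(G)\leq\binom n2-f(u,s,t).
\]
This bound is attained for every choice of the parameters.
\end{thm}

Here $u$ is the number of vertices of $G*K_t$ that the tiling leaves uncovered. The hypotheses exclude only trivial cases: if $n+t<rs$ then there is no room for $sK_r$, while if $n+t\geq rs$ and $t\geq(r-1)s$ then $G*K_t$ always contains $sK_r$. Theorem~\ref{fht} is the case $u=0$, as we check at the end of Section~\ref{proofsec}.

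\subsection{A density Hajnal--Szemer\'edi theorem}
For $t=0$ the problem is to find the Tur\'an number $\ex(n,sK_r)$. Erd\H os and Gallai~\cite{eg} did this for $r=2$, and Moon~\cite{moon} did so when $n$ is large compared with $r$ and $s$. Allen, B\"ottcher, Hladk\'y and Piguet~\cite{abhp} solved the case $r=3$ for all $s$ and sufficiently large $n$, and posed the problem for $r\geq4$. Hou, Hu, Liu and Zhang~\cite{hhlz} determined $\ex(n,sK_4)$ up to an additive error of $O(n)$. They conjectured that five constructions give the exact value for large $n$, and proposed $r+1$ candidate constructions for $r\geq5$. In another direction, the answer is known for all $n$ and $r$ when $s\leq4$; see Kostochka, Peng and Zhang~\cite{kpz}, as well as~\cite{kpxz} and the references in these papers. Theorem~\ref{main} answers the question in full.

\begin{col}\label{density}
For all $r\geq3$, $s\geq1$ and $n\geq rs$,
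\[
\ex(n,sK_r)=\binom n2-\min\left\{\min_{1\leq j\leq r-1}\tau_j\big(n+1-(r-j)s\big),\ \sum_{i=1}^{n-rs+1}\big(n-i(r-1)\big)^+,\ c(n,s)\right\}.
\]
\end{col}

Indeed, when $t=0$ every $j\leq r-1$ is admissible and $k_j=1$, so $b_j=\sum_{i=0}^{u}(n+1-r-ij)^+$ is smallest for $j=r-1$. For $r=3$, Corollary~\ref{density} removes the assumption in~\cite{abhp} that $n$ is large. For $r=4$ it proves the conjecture from~\cite{hhlz}, again for every $n$.

\smallskip

Section~\ref{notsec} fixes our notation, and Section~\ref{exsec} describes the graphs attaining the bound in Theorem~\ref{main}. The bound itself is proved in Section~\ref{proofsec}, where the only results we assume are Tur\'an's theorem and Theorem~\ref{hs}. Section~\ref{concsec} discusses some remaining questions.

\section{Notation}\label{notsec}

A \emph{clique} is a set of pairwise adjacent vertices, and an \emph{$r$-clique} is one of size $r$. For a graph $G$, let $|G|$ be its number of vertices and let $m(G):=\binom{|G|}{2}-e(G)$. We write $\nd_G(v):=|G|-1-d_G(v)$ for the number of \emph{non-neighbours} of $v$, and $\nd_G(S):=\sum_{v\in S}\nd_G(v)$. We omit the subscript when the graph is clear. Neither $m$ nor $\nd$ changes when we pass from $G$ to $G*K_t$. For every clique $K$ we have $m(G)=m(G-K)+\nd(K)$, and
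\begin{equation}\label{maximal}
\nd(K)\geq|G|-|K|\quad\text{if $K$ is a maximal clique of $G$.}
\end{equation}

The integer $r\geq3$ is fixed throughout. We drop the arguments of $a_j$, $b_j$, $c$ and $f$ when they are those of Theorem~\ref{main}. Since $\tau_j(x+1)-\tau_j(x)=\lfloor x/j\rfloor$ and $\tau_j(x+j)-\tau_j(x)=x$, we have
\begin{align}
a_j(u,s)-a_j(u-1,s)&=s+\lfloor u/j\rfloor,\label{du}\\
a_j(u,s)-a_j(u,s-1)&=u+1+j(s-1).\label{ds}
\end{align}
For admissible $j$ and $k_j\leq k\leq s$ we also define
\[
b_{j,k}:=\sum_{i=1}^{u+k}\big(rs+u+1-(r-j)k-ij\big)^+,
\]
so that $b_j=b_{j,k_j}$. Note that $j=1$ is always admissible.

\section{The extremal constructions for Theorem~\ref{main}}\label{exsec}

There are three types of construction. They generalise the two examples from~\cite{fht}, which are $A_1$ and $B_1$ with $u=0$, and examples given for $t=0$ in~\cite{abhp,hhlz,moon}. Classes of multipartite graphs are allowed to be empty.

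\begin{define}\label{exdef}
Let the parameters be as in Theorem~\ref{main}, and let $j$ be admissible.
\begin{itemize}
\item Let $A_j:=T_j(u+js+1)*K_{(r-j)s-1-t}$.
\item Put $y:=u+k_j$, $w:=(r-j)k_j-1$ and $L:=n+t-w$. If $L<jy$, let $B':=T_j(L)$. Otherwise, fix a class $Y$ of $T_j(jy)$, and form $B'$ from $T_j(jy)$ by adding a clique of $L-jy$ new vertices, joined to all classes except $Y$. In both cases let $B_j:=B'*K_{w-t}$.
\item If $\sigma\geq1$, consider the graphs obtained from a complete $(r-1)$-partite graph on $n$ vertices by making $2\sigma-1$ vertices of one class into a clique. Let $C$ be such a graph with as many edges as possible.
\end{itemize}
\end{define}

Each of these graphs has $n$ vertices. Clearly $m(A_j)=a_j$, and taking $z$ to be the size of the modified class shows that $m(C)=c$. Further, $m(B_j)$ equals $\tau_j(L)$ if $L<jy$, and $j\binom y2+y(L-jy)$ otherwise. In both cases this is $\sum_{i=1}^y(L-ij)^+=b_j$. The sharpness of Theorem~\ref{main} therefore follows from the next proposition.

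\begin{prop}
None of $A_j*K_t$, $B_j*K_t$ and $C*K_t$ contains $sK_r$.
\end{prop}

\begin{proof}
Every $r$-clique of $A_j*K_t$ uses at least $r-j$ of the $(r-j)s-1$ vertices outside the Tur\'an graph, so there are no $s$ disjoint ones.

Next consider $B_j*K_t=B'*K_w$. If $L<jy$, then every $r$-clique uses at least $r-j$ vertices of $K_w$, so there are at most $k_j-1<s$ disjoint ones. If $L\geq jy$, then a copy of $sK_r$ would cover at least $y-u=k_j$ vertices of $Y$. These would lie in distinct $r$-cliques, each using at least $r-j$ vertices of $K_w$. This is impossible as $w<(r-j)k_j$.

Finally, every $r$-clique of $C*K_t$ uses a vertex of $K_t$ or two vertices of the inserted clique. Hence there are at most $t+\sigma-1=s-1$ disjoint ones.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofsec}

As in~\cite{fht}, we argue by induction, deleting a vertex or a clique that meets many non-edges. Our main tool for finding one is Lemma~\ref{defect}, a defect form of Theorem~\ref{hs}. The clique it provides need not extend to an $r$-clique, and Lemma~\ref{dominate} deals with this by finding an $r$-clique and a vertex that can be deleted together. The graphs $B_j$ matter only when $u$ is small compared with $s$. In that range we first cover the vertices lying in no $r$-clique of $G$, using Lemmas~\ref{turan} and~\ref{cover}.

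\begin{lem}\label{defect}
Let $s\geq1$ and $u\geq0$, and let $H$ be a graph on $rs+u$ vertices that does not contain $sK_r$. Then $H$ has a clique $I$ with $1\leq|I|\leq r$ such that $\nd(x)\geq s$ for all $x\in I$ and
\[
\sum_{x\in I}\big(\nd(x)-s+1\big)\geq u+1.
\]
\end{lem}

\begin{proof}
Choose a vertex $v$ for which $D:=\nd(v)$ is maximum. Theorem~\ref{hs} with $p=s$ shows that $D\geq s$. Applied with $p=D+1$, it then shows that $r(D+1)>rs+u$, that is,
\begin{equation}\label{rD}
r(D-s+1)\geq u+1.
\end{equation}

We use induction on $u$. If $u=0$, take $I:=\{v\}$. Otherwise let $I'$ be the clique obtained by applying the lemma to $H-v$. Its sum, computed in $H-v$, is at least $u$, so we need to gain one. If $v$ has a non-neighbour in $I'$, take $I:=I'$. So suppose that $I'\cup\{v\}$ is a clique. If $|I'|<r$, take $I:=I'\cup\{v\}$. If $|I'|=r$ and some $x\in I'$ has $\nd_H(x)<D$, replace $x$ by $v$. In the remaining case $I'$ consists of $r$ vertices with $D$ non-neighbours each, and we may take $I:=I'$ by~\eqref{rD}.
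\end{proof}

\begin{lem}\label{dominate}
Suppose that a graph $H$ has both an $r$-clique and a maximal clique of size less than $r$. Then there are an $r$-clique $Q$ and a vertex $v\notin Q$ such that
\[
m(H)\geq m(H-Q-v)+|H|-r+1.
\]
\end{lem}

\begin{proof}
Call a clique \emph{good} if it is contained in a clique of size at least $r$, and \emph{bad} otherwise. The empty clique is good and some clique is bad. So there are a good clique $S$ and a vertex $v$ such that $S\cup\{v\}$ is a bad clique. Choose them with $|S|$ maximum. Then $|S|\leq r-2$. Let $Q$ be an $r$-clique containing $S$, and note that $v\notin Q$.

If $x,w\notin S$ are such that $S\cup\{x\}$ is a good clique and $S\cup\{w\}$ is a bad clique, then $x$ and $w$ are non-adjacent. Otherwise the pair $(S\cup\{x\},w)$ would contradict the choice of $(S,v)$. In particular, $v$ is non-adjacent to all of $Q\setminus S$, which gives at least two non-edges inside $Q\cup\{v\}$.

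Now let $w\notin Q\cup\{v\}$. If $S\cup\{w\}$ is not a clique, then $w$ has a non-neighbour in $S$. If it is a good clique, then $w$ is non-adjacent to $v$. If it is a bad clique, then $w$ is non-adjacent to all of $Q\setminus S$. Thus at least $2+(|H|-r-1)$ non-edges meet $Q\cup\{v\}$.
\end{proof}

The following extension of Tur\'an's theorem is due to Allen, B\"ottcher, Hladk\'y and Piguet~\cite{turannical,extension}. We include a short proof.

\begin{lem}\label{turan}
Let $j,y\geq1$. If $y$ vertices of a graph $G$ lie in no $(j+1)$-clique, then $m(G)\geq\sum_{i=1}^y(|G|-ij)^+$.
\end{lem}

\begin{proof}
Write $g(x):=\sum_{i=1}^y(x-ij)^+$ and use induction on $n:=|G|$. If $G$ has no $(j+1)$-clique, then $m(G)\geq\tau_j(n)\geq g(n)$ by Tur\'an's theorem. Otherwise let $P$ be a maximal clique of size $p\geq j+1$. Each of the $y$ given vertices lies outside $P$ and has at least $p-j+1$ non-neighbours in $P$. Every other vertex outside $P$ has at least one. Hence
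\[
m(G)\geq g(n-p)+(n-p)+y(p-j)\geq g(n-p+j)+y(p-j)\geq g(n).\qedhere
\]
\end{proof}

We next compare the numbers $a_j$, $b_j$ and $c$. In Lemmas~\ref{alem}--\ref{cover} the parameters are as in Theorem~\ref{main}.

\begin{lem}\label{alem}
Let $j\geq1$.
\begin{enumerate}[(a)]
\item If $u+1\leq js$, then $a_j\leq a_{j+1}$.
\item If $u+1\geq(j+1)(s-1)$, then $a_j\geq a_{j+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Separating the first $s$ terms of the sum defining $a_j$ gives $a_j=s(u+1)+j\binom s2+\tau_j(u+1)$. Therefore
\[
a_{j+1}-a_j=\binom s2-\sum_{i\geq1}\min\{i,(u+1-ij)^+\}.
\]
In (a), the terms with $i\geq s$ vanish. In (b), the $i$th term equals $i$ for every $i\leq s-1$.
\end{proof}

\begin{lem}\label{blem}
Let $j$ be admissible and $k_j\leq k\leq s$. If $b_{j,k}<\min\{a_1,a_j\}$, then $r(u+k)\leq s-k$ and $b_j\leq b_{j,k}$. Consequently, $b_{j,k}\geq f$ always holds, and $b_j\geq\min\{a_1,a_j\}$ whenever $s<3u+4$.
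\end{lem}

\begin{proof}
Suppose that $b_{j,k}<\min\{a_1,a_j\}$. Put $y:=u+k$, $h:=s-k$, $L:=rs+u+1-(r-j)k$ and
\[
x:=L-jy=rh+1-(j-1)u.
\]
If $x\leq0$, then $b_{j,k}=\tau_j(L)\geq a_j$, since $L\geq u+js+1$. So $x\geq1$, which means that $(j-1)u\leq rh$. Now
\[
b_{j,k}=j\binom y2+yx\quad\text{and}\quad a_1=\binom y2+y(h+1)+\binom{h+1}2.
\]
As $y-1\geq u$, it follows that
\begin{equation}\label{bcomp}
0>2(b_{j,k}-a_1)\geq y\big(2(r-1)h-(j-1)u\big)-h(h+1).
\end{equation}
Substituting $(j-1)u\leq rh$ into~\eqref{bcomp} gives $h>0$ and $(r-2)y\leq h$. So in fact $(j-1)u\leq h$, and substituting this into~\eqref{bcomp} gives $(2r-3)y\leq h$. Thus $ry\leq h$.

Moreover, $x>(r-1)h\geq(r-j)y$. If $k>k_j$, we therefore have
\[
b_{j,k-1}=b_{j,k}-x+(r-j)(y-1)<b_{j,k}.
\]
Repeating the argument with $k-1$ in place of $k$, and so on, yields $b_j\leq b_{j,k}$. The final assertions follow, since $r(u+k)\leq s-k$ implies $s\geq3u+4$.
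\end{proof}

\begin{lem}\label{clem}
Suppose that $\sigma=s-t\geq1$.
\begin{enumerate}[(a)]
\item If $u+1\leq(r-2)s$, then $c\geq a_{r-2}$.
\item If $t=0$, then $c\leq a_{r-2}$.
\item We have $c\leq c(n-1,\sigma)+\lfloor\frac{n-1}{r-1}\rfloor$ and $c\leq c(n-r+1,\sigma)+n-r+1$.
\item If $\sigma\geq2$, then $\min\{c,a_{r-1}\}\leq c(n-r,\sigma-1)+u+1+(r-1)(s-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), write the value of $z$ attaining $c$ as $z=2\sigma-1+t+h$. Then $n-z=x-h$, where $x:=u+(r-2)s+1\leq2(r-2)s$. If $h\leq0$, then $c\geq\tau_{r-2}(x)=a_{r-2}$. If $h\geq1$, then
\[
a_{r-2}-\tau_{r-2}(n-z)\leq h\left\lfloor\frac{x-1}{r-2}\right\rfloor\leq h(2s-1).
\]
So it suffices to show that
\[
\binom z2-\binom{2\sigma-1}2=\binom{t+h}2+(t+h)(2s-2t-1)
\]
is at least $h(2s-1)$. For fixed $h$ and $s$, the right-hand side is concave in $t\in[0,s-1]$. It exceeds $h(2s-1)$ by $h(h-1)/2\geq0$ at $t=0$, and by $(s-h)(s-h-1)/2\geq0$ at $t=s-1$. This proves (a).

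For (b), take $z=2s-1$. For (c), start with the graph $C$ of Definition~\ref{exdef} on $n-1$ vertices and add a vertex to a smallest class, or start with the one on $n-r+1$ vertices and add a vertex to every class.

For (d), note that $u+1+(r-1)(s-1)=n-r-\sigma+2$. Take a graph attaining $c(n-r,\sigma-1)$, and let its modified class have size $z=2\sigma-3+y$. If $y\leq\sigma-1$, add two vertices to the inserted clique and one vertex to each of the other $r-2$ classes. This creates $2y+(n-r-z)\leq n-r-\sigma+2$ non-edges, which gives the required bound on $c$. If $y\geq\sigma$, then the modified class contains $\binom y2+y(2\sigma-3)\geq\binom{y+\sigma-1}2$ non-edges. Hence
\[
c(n-r,\sigma-1)\geq\binom{y+\sigma-1}2+\tau_{r-2}(n-r-z)\geq\tau_{r-1}(n-r-\sigma+2)=a_{r-1}(u,s-1),
\]
and~\eqref{ds} gives the required bound on $a_{r-1}$.
\end{proof}

Our last lemma explains why the numbers $b_j$ occur in the theorem.

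\begin{lem}\label{cover}
Let $G$ be an $n$-vertex graph with $m(G)<f$ such that $G*K_t$ does not contain $sK_r$. Let $Y$ be the set of vertices of $G$ that lie in no $r$-clique of $G$. Then $G*K_t$ has a $K_r$-tiling with at most $(|Y|-u)^+$ members that covers all but at most $u$ vertices of $Y$.
\end{lem}

\begin{proof}
Set $G_0:=G$. As long as $G_{i-1}$ contains more than $u$ vertices of $Y$, let $Q_i$ be a largest clique of $G_{i-1}$ among those meeting $Y$, and set $G_i:=G_{i-1}-Q_i$. This process takes at most $(|Y|-u)^+$ steps, and $r>|Q_1|\geq|Q_2|\geq\cdots$. If $\sum_i(r-|Q_i|)\leq t$, then completing each $Q_i$ with vertices of $K_t$ gives the required tiling.

Otherwise, let $k$ be least such that $\sum_{i\leq k}(r-|Q_i|)\geq t+1$, and put $j:=|Q_k|$. The cliques $Q_1,\dots,Q_{k-1}$ can be completed to disjoint $r$-cliques of $G*K_t$, so $k\leq s$. Also $(r-j)k\geq t+1$, so $j$ is admissible and $k\geq k_j$. Let $L:=n+t+1-(r-j)k$. For $0\leq i\leq k$ we have
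\[
|G_i|\geq|G_k|+(k-i)j\geq n-(rk-t-1)+(k-i)j=L-ij.
\]
Each $Q_i$ is a maximal clique of $G_{i-1}$, so $m(G_{i-1})-m(G_i)\geq|G_i|$ by~\eqref{maximal}. Further, $G_{k-1}$ contains at least $u+1$ vertices of $Y$, and none of them lies in a $(j+1)$-clique of $G_{k-1}$. Lemmas~\ref{turan} and~\ref{blem} now give
\[
m(G)\geq\sum_{i=1}^{k-1}|G_i|+\sum_{i=1}^{u+1}\big(|G_{k-1}|-ij\big)^+\geq\sum_{i=1}^{u+k}(L-ij)^+=b_{j,k}\geq f,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Sharpness was shown in Section~\ref{exsec}. Suppose that the bound fails, and take a counterexample $G$ with $n+t=rs+u$ minimum. Thus $H:=G*K_t$ does not contain $sK_r$, and $m(G)<f$. By minimality,
\begin{equation}\label{ih}
m(G')\geq f(u',s',t')
\end{equation}
whenever $s'\geq1$, $u',t'\geq0$, and $G'*K_{t'}$ is a graph on $rs'+u'<rs+u$ vertices that does not contain $s'K_r$. (The condition $t'<(r-1)s'$ holds automatically for such a graph.)

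If $H$ has no $r$-clique, then $j:=r-t-1$ is admissible and $G$ has no $(j+1)$-clique. Admissibility gives $n\geq u+js+1$, so $m(G)\geq\tau_j(n)\geq a_j$ by Tur\'an's theorem, a contradiction. Hence $H$ has an $r$-clique, and in particular $s\geq2$.

\smallskip

{\it Case (i): $u\leq s-2$.}
We first show that
\begin{equation}\label{light}
\nd(Q)\leq u+s-1\quad\text{for every $r$-clique $Q$ of $G$.}
\end{equation}
Given such a $Q$, we have $m(G-Q)\geq f(u,s-1,t)$ by~\eqref{ih}. By Lemmas~\ref{alem}(a) and~\ref{clem}(a), at the parameters $(u,s-1,t)$ the number $a_1$ is at most every $a_j$, and at most $c$ if this is defined. So there are two possibilities. The first is that $f(u,s-1,t)=a_1(u,s-1)=a_1(u,s)-(u+s)$. The second is that $f(u,s-1,t)=b_j(u,s-1,t)<a_1(u,s-1)$ for some $j$ with $t<(r-j)(s-1)$. Then Lemma~\ref{blem} gives $r(u+k_j)\leq s$, and so
\[
b_j(u,s,t)\leq b_j(u,s-1,t)+r(u+k_j)\leq f(u,s-1,t)+s.
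\]
In both cases $m(G)<f(u,s,t)\leq m(G-Q)+u+s$, which proves~\eqref{light}.

Let $Y$ be as in Lemma~\ref{cover}, and let $q<s$ be the number of members of the tiling given by that lemma. Delete from $H$ the vertices of this tiling and $u$ further vertices, including all uncovered vertices of $Y$. The remaining graph has $r(s-q)$ vertices and no $K_r$-factor. By Theorem~\ref{hs}, it contains a vertex $v$ with $\nd(v)\geq s-q\geq1$. Then $v\in V(G)\setminus Y$, so $G$ has an $r$-clique $K\cup\{v\}$ with $|K|=r-1$.

Let $Z$ be the set of vertices with a non-neighbour in $K$. Every vertex of $G-Z$ lies in an $r$-clique of $G$, so $Y\subseteq Z$. By~\eqref{light},
\[
|Y|\leq|Z|\leq\nd(K)\leq u+q-1.
\]
As $q\leq(|Y|-u)^+$, this forces $q=0$, and hence $|Z|<u$.

Apply Lemma~\ref{defect} to $H-Z$, with $u-|Z|$ in place of $u$, to obtain a clique $I$. The vertices of $K$ and of $K_t$ have no non-neighbours in $H-Z$. So $I\subseteq V(G)\setminus K$, and $I\cup K$ is a clique of $G$. If $|I|\geq2$, then an $r$-clique $Q\subseteq I\cup K$ containing two vertices of $I$ has $\nd(Q)\geq2s>u+s$. If $|I|=1$, then $\nd(I\cup K)\geq(u-|Z|+s)+|Z|=u+s$. Both conclusions contradict~\eqref{light}.

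\smallskip

From now on $u\geq s-1\geq1$. We will apply~\eqref{ih} only with $u'\geq u-1$ and $s'\leq s$, so that $s'<3u'+4$. By Lemma~\ref{blem}, we may therefore ignore the numbers $b_j$ in the minimum defining $f(u',s',t')$.

Let $I$ be the clique obtained by applying Lemma~\ref{defect} to $H$, and put $i:=|I|$. Then $I\subseteq V(G)$ and
\begin{equation}\label{heavy}
\nd(I)\geq u+1+i(s-1).
\end{equation}

\smallskip

{\it Case (ii): $i\leq r-2$, $t<(r-i)s$ and $u\geq i(s-1)$.}
By~\eqref{heavy}, some $v\in I$ has $\nd(v)\geq s+\lfloor u/i\rfloor$. Applying~\eqref{ih} to $G-v$ gives
\[
m(G)\geq f(u-1,s,t)+s+\lfloor u/i\rfloor.
\]
Here $i$ is admissible, and $a_1(u-1,s)\geq\dots\geq a_i(u-1,s)$ by Lemma~\ref{alem}(b). So if $f(u-1,s,t)=a_j(u-1,s)$ for an admissible $j$, we may take $j\geq i$. Then~\eqref{du} yields $m(G)\geq a_j$, a contradiction.

Otherwise $\sigma\geq1$ and $f(u-1,s,t)=c(n-1,\sigma)<a_{r-2}(u-1,s)$. Lemma~\ref{clem}(a) then implies that $u>(r-2)s$, whence
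\[
\frac{n-1}{r-1}\leq s+\frac{s+u}{r-1}\leq s+\frac u{r-2}\leq s+\frac ui.
\]
Lemma~\ref{clem}(c) now gives $m(G)\geq c$, a contradiction.

\smallskip

In the remaining cases we may assume that
\begin{equation}\label{alt}
i\geq r-1\quad\text{or}\quad t\geq(r-i)s\quad\text{or}\quad u+1\leq i(s-1).
\end{equation}
Extend $I$ to a clique $K$ of $G$ of size $\ell\leq r$ such that either $\ell=r$ or $K$ is maximal in $G$. Put $p:=\min\{i,r-2\}$.

\smallskip

{\it Case (iii): $\ell+t\geq r$.}
Let $t':=t-(r-\ell)$. Together with $r-\ell$ vertices of $K_t$, the clique $K$ forms an $r$-clique. So $(G-K)*K_{t'}$ does not contain $(s-1)K_r$, and
\[
m(G)\geq f(u,s-1,t')+\nd(K).
\]
Note that the second alternative in~\eqref{alt} implies $t'\geq(r-i)(s-1)$.

Suppose that $f(u,s-1,t')=a_j(u,s-1)$ for some $j$ with $t'<(r-j)(s-1)$, and take the least such $j$. Each alternative in~\eqref{alt} gives $j\leq i$; for the third we use Lemma~\ref{alem}(a). Hence $t<(r-j)(s-1)+r-\ell\leq(r-j)s$, so $j$ is admissible. By~\eqref{heavy} and~\eqref{ds} we have $m(G)\geq a_j$, a contradiction.

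Therefore $t'<s-1$ and $f(u,s-1,t')=c(n-\ell,s-1-t')<a_{r-2}(u,s-1)$. Lemma~\ref{clem}(a) gives $u+1>(r-2)(s-1)$. If $i\leq r-2$, then all three alternatives in~\eqref{alt} fail. So $\ell\geq i\geq r-1$.

If $\ell=r-1$, then $\sigma=s-1-t'\geq1$, and $\nd(K)\geq n-r+1$ by~\eqref{maximal}. Thus $m(G)\geq c$ by Lemma~\ref{clem}(c). If $\ell=r$, then $\sigma-1=s-1-t'\geq1$ and $r-1$ is admissible. Thus $m(G)\geq\min\{c,a_{r-1}\}$ by~\eqref{heavy} and Lemma~\ref{clem}(d). Both conclusions contradict $m(G)<f$.

\smallskip

{\it Case (iv): $\ell+t<r$ and $u+1\leq p(s-1)$.}
Now $K\cup V(K_t)$ is a maximal clique of $H$ of size less than $r$. Let $Q$ and $v$ be given by Lemma~\ref{dominate}. The graph $H-Q-v$ has $r(s-1)+u-1$ vertices and does not contain $(s-1)K_r$. So
\[
m(G)=m(H)\geq f(u-1,s-1,0)+u+1+r(s-1).
\]
By Lemmas~\ref{alem}(a) and~\ref{clem}(a), we have $f(u-1,s-1,0)=a_j(u-1,s-1)$ for some $j\leq p$. Take the largest $j\leq p$ with this property. We claim that
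\[
u/j\leq(r-j-1)(s-1).
\]
If $j=p$, this holds because $u/p\leq s-1$ and $p\leq r-2$. If $j<p$, then $j\leq r-3$ and $a_{j+1}(u-1,s-1)>a_j(u-1,s-1)$. Lemma~\ref{alem}(b) then gives $u<(j+1)(s-2)\leq2j(s-1)$, and the claim follows. By~\eqref{du} and~\eqref{ds},
\[
a_j(u,s)-a_j(u-1,s-1)=u+1+(j+1)(s-1)+\lfloor u/j\rfloor\leq u+1+r(s-1).
\]
Thus $m(G)\geq a_j$. Since $t<r-\ell\leq r-j$, the index $j$ is admissible, and we have a contradiction.

\smallskip

{\it Case (v): $\ell+t<r$ and $u\geq p(s-1)$.}
If $i\leq r-2$, then $p=i$ and $t<r-i$, so all three alternatives in~\eqref{alt} fail. Hence $i=\ell=r-1$, $t=0$ and $p=r-2$. By~\eqref{maximal}, some $v\in K$ has $\nd(v)\geq\lceil\frac{n-r+1}{r-1}\rceil=\lfloor\frac{n-1}{r-1}\rfloor$. Lemmas~\ref{alem}(b) and~\ref{clem}(b) give
\[
a_1(u-1,s)\geq\dots\geq a_{r-2}(u-1,s)\geq c(n-1,s).
\]
Applying~\eqref{ih} to $G-v$, we obtain
\[
m(G)\geq\min\{c(n-1,s),\,a_{r-1}(u-1,s)\}+\left\lfloor\frac{n-1}{r-1}\right\rfloor\geq\min\{c,a_{r-1}\}\geq f.
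\]
The second inequality uses Lemma~\ref{clem}(c) and~\eqref{du}, noting that $s+\lfloor\frac u{r-1}\rfloor=\lfloor\frac{n-s}{r-1}\rfloor$. This contradiction completes the proof.
\end{proof}

To recover Theorem~\ref{fht}, let $u=0$. Lemmas~\ref{alem}(a) and~\ref{clem}(a) show that $c$ and all the $a_j$ are at least $a_1=\binom{s+1}2$. For admissible $j$ and $k=k_j$, Lemma~\ref{blem} gives
\[
b_j=\sum_{i=1}^k\big(r(s-k)+1+j(k-i)\big)\geq b_{1,k}\geq\min\{a_1,b_1\}.
\]
So $f=\min\{a_1,b_1\}$. With $k$ and $q$ as in Theorem~\ref{fht}, we have $(r-1)k=t+r-1-q$, and therefore $b_1=\binom k2+k(n-k-(r-2-q))$.

\section{Concluding remarks}\label{concsec}

Only one of the graphs $B_j$ is needed when $u=0$, and only one when $t=0$, but in general none can be omitted. Indeed, let $u=1$ and $t=r-j-1$, and let $s$ be large. Then $c$ and all the $a_i$ grow quadratically in $s$, whereas $b_i=(1+k_i)rs+O(1)$. We have $k_i=1$ exactly when $i\leq j$, and $b_1>\dots>b_j$. So $b_j$ is the only term attaining $f$.

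We have not described all the extremal graphs. Definition~\ref{exdef} does not list them all: for $r=3$ and $t=0$, the graph $B_2$ is one member of a family of extremal graphs found in~\cite{abhp}.

Finally, Kostochka, Peng, Xiang and Zhang~\cite{kpxz} recently determined the Tur\'an number of three disjoint cliques of arbitrary sizes. This suggests the following common extension of their result and ours.

\begin{question}
Given $n$, $t$ and $r_1,\dots,r_s$, how many edges can an $n$-vertex graph $G$ have if $G*K_t$ does not contain vertex-disjoint copies of $K_{r_1},\dots,K_{r_s}$?
\end{question}

\end{document}
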